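\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\numberwithin{lem}{section}
\numberwithin{prop}{section}
\numberwithin{ex}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[CR embeddings in the critical codimension]{CR embeddings of strictly pseudoconvex hypersurfaces into spheres in the critical codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
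We classify all smooth strictly pseudoconvex hypersurfaces $M^{2n+1}$, $n\geq2$, that admit two CR embeddings into a sphere $\bS^{2N+1}$, $N-n\leq n$, which do not differ by an automorphism of the target. We also classify the embeddings. There are exactly two possibilities. Either $M$ is spherical and the embeddings are linear or Whitney maps, or $M$ belongs to an explicit family of non-spherical hypersurfaces defined by Jacobi theta functions. Each member of this family has a circle of inequivalent embeddings in codimension $n$, and no embedding in lower codimension.
\end{abstract}

\maketitle

\section{Introduction}

The sphere is the flat model of strictly pseudoconvex CR geometry \cite{CM74}. A basic question about a smooth, connected, strictly pseudoconvex hypersurface $M=M^{2n+1}\subset\bC^{n+1}$ is in how many ways it can be realized inside the unit sphere $\bS^{2N+1}\subset\bC^{N+1}$. By an {\it embedding} we shall mean a non-constant smooth CR mapping $f\colon M\to\bS^{2N+1}$. Such a mapping is a transversal immersion by the Hopf lemma; global injectivity plays no role. Two embeddings are {\it congruent}, written $f\sim g$, if $g=T\circ f$ for an automorphism $T$ of the target sphere.

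When $M$ is itself a sphere, every embedding with $N<2n$ is congruent to the linear embedding $L$ (Webster \cite{We79}, Faran \cite{Fa86}, Huang \cite{Hu99}). In the critical codimension $N-n=n$ there appears the Whitney map
$$
\cW(x,z)=(x^2,z,xz),\qquad (x,z)\in\bC\times\bC^n.
$$
Huang and Ji \cite{HJ01} proved that, for $n\geq2$, it is the only new map up to automorphisms of source and target. See \cite{Wa} for a local approach to this theorem, and \cite{HJY14}, \cite{GN24}, \cite{WYZ26} for sphere maps in higher codimension.

Less is known for general $M$. Let $\mu(M)$ denote the {\it CR complexity} of $M$, i.e.\ the least codimension $N-n$ of an embedding. The basic rigidity result is due to Ebenfelt, Huang and Zaitsev.

\begin{thm}[\cite{EHZ04}, \cite{EHZ05}]\label{EHZ}
If $N-n+\mu(M)<n$, then any two embeddings $M\to\bS^{2N+1}$ are congruent.
\end{thm}

Partial rigidity and local rigidity beyond this range are studied in \cite{Eb13} and \cite{DLR17}. Ebenfelt and Minor \cite{EM} began the search for a Huang--Ji theorem for general $M$. They showed that a hypersurface $M^5$ has at most two congruence classes of embeddings into $\bS^7$. They also noted the lack of non-spherical examples with inequivalent embeddings in the codimension where rigidity first may fail.

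In this paper we prove such a theorem for every $M$ with $n\geq2$, with no assumption on its CR complexity. Non-spherical examples do exist, and they come from elliptic curves. To describe them, fix $\tau>0$ and $\lambda=(\lambda_1,\dots,\lambda_n)\in\bR^n$, and consider the Jacobi theta functions
$$
\vartheta_2(x)=\sum_{k\in\frac12+\bZ}e^{-\pi\tau k^2+2\pi ikx},\qquad
\vartheta_3(x)=\sum_{k\in\bZ}e^{-\pi\tau k^2+2\pi ikx}.
$$
Let $E=E(\tau,\lambda)$ be the set of $(x,z)\in\bC\times\bC^n$ with $|\re x|\leq1/4$ and
\begin{equation}\label{E}
\sum_{j=1}^n\vartheta_3(2\re x+2\lambda_j)\,|z_j|^2=\vartheta_2(2\re x).
\end{equation}
Put
$$
\alpha_\nu(x)=\sum_{k\in\nu+2\bZ}e^{-\pi\tau k^2/2+2\pi ikx},\qquad
\beta_\pm=\frac{\alpha_{1/2}\pm\alpha_{-1/2}}{\sqrt2},
$$
and define mappings into $\bC^{2n+1}$ by
\begin{equation}\label{Psi}
\Psi_0(x,z)=\frac{\big(\beta_-(x),\ z_j\alpha_0(x+\lambda_j),\ z_j\alpha_1(x+\lambda_j)\big)_{1\leq j\leq n}}{\beta_+(x)}
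\end{equation}
and $\Psi_t(x,z)=\Psi_0(x+it,z)$, $t\in\bR$. Our main result is the following.

\begin{thm}\label{Main}
Let $M\subset\bC^{n+1}$, $n\geq2$, be a smooth, connected, strictly pseudoconvex hypersurface, and let $f,g\colon M\to\bS^{2N+1}$, $N\leq2n$, be embeddings that are not congruent. Then $N=2n$ and, after possibly interchanging $f$ and $g$, one of the following holds.
\medskip

\noindent{\rm{\bf (i)}} Near each point of $M$ there is a CR diffeomorphism $\phi$ onto an open subset of $\bS^{2n+1}$ such that $f\sim\cW\circ\phi$, and either $g\sim L\circ\phi$ or $g\sim\cW\circ R\circ\phi$ for an automorphism $R$ of $\bS^{2n+1}$.
\smallskip

\noindent{\rm{\bf (ii)}} There are $\tau,\lambda,t$ such that near each point of $M$ there is a CR diffeomorphism $\phi$ onto an open subset of $E(\tau,\lambda)$ with $f\sim\Psi_0\circ\phi$ and $g\sim\Psi_t\circ\phi$.
\end{thm}

The second alternative occurs for all values of the parameters.

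\begin{thm}\label{Ell}
Let $n\geq2$. Then $E(\tau,\lambda)$ is a strictly pseudoconvex hypersurface, and the following hold for each connected open $U\subset E(\tau,\lambda)$.
\medskip

\noindent{\rm{\bf (i)}} Each $\Psi_t$ is an embedding $U\to\bS^{4n+1}$, and $\Psi_t\sim\Psi_{t'}$ if and only if $t-t'\in\frac\tau2\bZ$.
\smallskip

\noindent{\rm{\bf (ii)}} Every embedding $U\to\bS^{4n+1}$ is congruent to some $\Psi_t$. In particular, $\mu(U)=n$ and $U$ is nowhere spherical.
\end{thm}

Thus an embedding of least codimension need not be unique, and need not even be isolated. On the other hand, the two theorems give:

\begin{cor}\label{Cor}
Let $M$ be as in Theorem \ref{Main}. Any two embeddings $M\to\bS^{2N+1}$ are congruent if $N<2n$. The same holds for $N=2n$ if $M$ is not spherical and $\mu(M)<n$.
\end{cor}

In particular, the bound two in \cite{EM} can be replaced by one. The range in the second statement is sharp, and for $n=1$ there are further exceptions, which we do not classify; see Section \ref{Examples}.

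The proofs in \cite{EHZ04} and \cite{EM} rest on the CR Gauss equation. Ours is global. We first show, by adapting the method of Ax \cite{Ax71}, that $f$ and $g$ are restrictions of morphisms defined on a projective variety, which send a common real algebraic hypersurface into the sphere. If $f\not\sim g$, then the Segre varieties of the sphere cut one of the two images in reducible divisors. This forces that image to contain its own dual variety and to be ruled over a curve. Comparing the two maps shows that the curve has genus zero or one, and these are the two cases of Theorem \ref{Main}. The use of orthogonality is in the spirit of \cite{GN24}. The argument with dual varieties is related to work of Zak \cite{Zak93} and Ein \cite{Ein86} on smooth varieties, and our use of the Hodge index theorem follows Nori \cite{No83}.

\section{Basic Setup}

A nondegenerate Hermitian space with exactly one negative eigenvalue will be called {\it Lorentzian}. It has no isotropic subspace of dimension two. We regard the ball and the sphere as the sets of negative and null lines in a Lorentzian $\bC^{N+2}$. By Witt's theorem, an isometry between Lorentzian subspaces is induced by an automorphism of the sphere. CR functions on $M$ extend holomorphically to the pseudoconvex side, and therefore have the unique continuation property \cite{BER99}.

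Let $X$ be a projective manifold, $\bar X$ its conjugate, and $V$ a nondegenerate Hermitian space. Let $F\colon X\to\bP(V)$ be a morphism that is {\it full}, i.e.\ whose image lies in no hyperplane, and put $H=F^*\mathcal O(1)$. Then
$$
r_F(z,\bar w)=\langle F(z),F(w)\rangle
$$
is a holomorphic section of $H\boxtimes\bar H$ on $X\times\bar X$. We denote its divisor by $D_F$. For a divisor $D$ on $X\times\bar X$, we write $D_w\subset X$ for its slice over $w$.

Since $F$ is full, $r_F(z,\cdot)$ never vanishes identically, so no component of $D_F$ is pulled back from a factor. Consequently, for general $w$, each component of $D_{F,w}$ moves with $w$ and lies in no prescribed proper subvariety. In particular, we may blow up $X$ freely when comparing such divisors.

\begin{lem}\label{Unique}
If $F\colon X\to\bP(V)$ and $G\colon X\to\bP(V')$ are full and $D_F=D_G$, then $G=T\circ F$, where $T\colon V\to V'$ is a linear isomorphism preserving the Hermitian forms up to a real factor.
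\end{lem}

\begin{proof}
Restricting to a slice gives $F^*\mathcal O(1)\cong G^*\mathcal O(1)$. Hence $r_G=c\,r_F$ with $c$ a real constant. The sections $r_F(\cdot,\bar w)$ span $V^*$, so $r_F$ determines $V$, the map $F$ and the Hermitian form. The same holds for $G$.
\end{proof}

The next lemma says that a strictly pseudoconvex hypersurface imposes at most one algebraic relation between holomorphic and antiholomorphic functions. Let $\rho(z,\zeta)$ be the Taylor series of a defining function of $M$ at a point, with $\zeta$ in place of $\bar z$. Let $\cK$, $\bar\cK$ and $\cL$ be the fraction fields of $\bC[[z]]$, $\bC[[\zeta]]$ and $\bC[[z,\zeta]]/(\rho)$. The first two are subfields of the third.

\begin{lem}\label{Ax}
Suppose that $\phi_1,\dots,\phi_a\in\cK$ are algebraically independent over $\bC$, and so are $\psi_1,\dots,\psi_b\in\bar\cK$. Then together they generate a subfield of $\cL$ of transcendence degree at least $a+b-1$.
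\end{lem}

\begin{proof}
We work with K\"ahler differentials over $\bC$. Recall that elements of $\cL$ are algebraically independent exactly when their differentials are linearly independent. It suffices to show that $W=\cL\,d\cK\cap\cL\,d\bar\cK\subset\Omega_{\cL/\bC}$ has dimension at most one over $\cL$.

We may use $(z,\zeta_1,\dots,\zeta_n)$ as formal coordinates on $\rho=0$. Let $\mathcal T$ be the $\cL$-span of the $2n+1$ coordinate derivations. The derivations $\bar L_j=\partial/\partial\zeta_j$ kill $\cK$, and $\cK$ is their common field of constants. There are also $n$ derivations $L_j\in\mathcal T$ killing $\bar\cK$, and these $2n$ derivations are independent. Every form in $W$ annihilates all of them. So the space $W_0$ of forms in $W$ that annihilate $\mathcal T$ has codimension at most one in $W$. We shall show that $W_0=0$.

First, $W_0$ is stable under the Lie derivative along $\bar L=\bar L_j$. Indeed, the Lie derivative preserves the annihilator of $\mathcal T$, and it preserves $\cL\,d\cK$ because $\bar L\cK=0$. If $\omega=\sum b_i\,d\psi_i\in W_0$ with $\psi_i\in\bar\cK$, then the chain rule gives
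$$
\operatorname{Lie}_{\bar L}\omega\equiv\sum_{k=1}^{n+1}\Big(\sum_ib_i\frac{\partial\psi_i}{\partial\zeta_k}\Big)\,d(\bar L\zeta_k)\pmod{\cL\,d\bar\cK}.
$$
The inner sum is the value of $\omega$ on an element $Z_k\in\mathcal T$ with $Z_k\zeta_l=\delta_{kl}$, so it vanishes.

Suppose that $W_0\neq0$. Using a transcendence basis of $\cK$, choose a nonzero $\omega=\sum a_i\,d\phi_i\in W_0$ with as few terms as possible and $a_1=1$. Then $\operatorname{Lie}_{\bar L_j}\omega=\sum(\bar L_ja_i)\,d\phi_i$ has fewer terms, so it is zero. Thus all $a_i$ lie in $\cK$. We can also write $\omega=\sum b_i\,d\psi_i$, with $\psi_i\in\bar\cK$ algebraically independent.

Now let $\cL_2$ be the fraction field of
$$
\bC[[z,\zeta,\zeta^*]]\big/\big(\rho(z,\zeta),\rho(z,\zeta^*)\big).
$$
The two natural embeddings $\cL\to\cL_2$ agree on $\cK$, and hence send $\omega$ to the same nonzero form. It follows that the elements $\psi_i(\zeta)$, $\psi_i(\zeta^*)$ are together algebraically dependent in $\cL_2$. But the Levi form is nonzero, so $\partial_z\rho(z,\zeta)$ and $\partial_z\rho(z,\zeta^*)$ are linearly independent over $\cL_2$. The projection to $(\zeta,\zeta^*)$ therefore has generic rank $2n+2$, and $\bC[[\zeta,\zeta^*]]\to\cL_2$ is injective. Since the two copies of $\bar\cK$ are linearly disjoint in the fraction field of $\bC[[\zeta,\zeta^*]]$, this is a contradiction.
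\end{proof}

\begin{prop}\label{Alg}
Let $f,g\colon M\to\bS^{2N+1}$ be embeddings. There are a projective manifold $X$ of dimension $\hat n+1\geq n+1$, Lorentzian subspaces $V,V'\subset\bC^{N+2}$, and full, generically finite morphisms $F\colon X\to\bP(V)$, $G\colon X\to\bP(V')$ with the following properties.
\medskip

\noindent{\rm{\bf (i)}} The map $(F,G)$ is birational onto its image.
\smallskip

\noindent{\rm{\bf (ii)}} $D_F$ and $D_G$ have a common irreducible component $\cM$ of multiplicity one, which contains the complexification of a strictly pseudoconvex real hypersurface $\hat M$ in an open subset of $X$.
\smallskip

\noindent{\rm{\bf (iii)}} On an open subset of $M$ there is a CR immersion $\Phi$ into $\hat M$ with $f=F\circ\Phi$ and $g=G\circ\Phi$.
\end{prop}

\begin{proof}
Put $\Phi=(f,g)$. By the Noetherian property, there is an open $U\subset M$ such that the ideal $I$ of polynomial relations among the components of $(\Phi,\bar\Phi)$ on $U$ does not grow when $U$ is shrunk.

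We claim that at some point of $U$ every polynomial outside $I$ has a nonzero Taylor series. Let $A$ be a finite-dimensional space of polynomials modulo $I$, and let $A_k(p)$ be the subspace with vanishing $k$-jet at $p$. Near each point of a dense open set there is a $k$ for which $A_k(p)=A_{k+1}(p)$ has constant dimension. Differentiation shows that $A_k(p)$ is then locally independent of $p$. Its elements vanish on an open set, so $A_k(p)=0$. The claim follows from Baire's theorem.

In particular $I$ is prime. Let $X_0$ be the complex Zariski closure of $\Phi(U)$. By Lemma \ref{Ax}, the variety $\cM$ of $I$ has codimension at most one in $X_0\times\bar X_0$.

Choose $p\in U$ such that $X_0$ is smooth at $\Phi(p)$, and regard $f$ and $g$ as coordinate projections on $X_0$. By transversality, $\rho_1=\|f\|^2-1$ and $\rho_2=\|g\|^2-1$ have nonzero differentials on $X_0$ at $\Phi(p)$. Their complexifications vanish on $\cM$. Hence $\cM$ is a divisor, and both are local equations for it. So $\rho_1=u\rho_2$ with $u\neq0$, and these functions define a real hypersurface $\hat M$. Comparing Levi forms gives
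$$
\|df(v)\|^2=u\,\|dg(v)\|^2,\qquad v\in T^{1,0}\hat M.
$$
As $(df,dg)$ is injective, both sides are positive definite. Thus $\hat M$ is strictly pseudoconvex. Since $\ker df$ and $\ker dg$ lie in $T^{1,0}\hat M$, both maps are immersions of $X_0$ at $\Phi(p)$.

Let $X$ be a smooth projective model of $X_0$ on which $f$ and $g$ extend to morphisms $F$ and $G$, and let $V,V'$ be the spans of their images. These contain negative vectors, so they are Lorentzian.
\end{proof}

We write $Q_w=\cM_w$ for the Segre variety of $w$. By Levi nondegeneracy, the map $(z,w)\mapsto(z,T_zQ_w)$ is generically finite on $\cM$. This has two consequences for general $w$:
\medskip

\noindent{\bf (S1)} each component of $Q_w$ determines $w$ up to finitely many choices;
\smallskip

\noindent{\bf (S2)} the hyperplanes $T_wQ_z$, $z\in Q_w$, fill an open subset of $\bP(T^*_wX)$.

\section{The Dual Variety}\label{Dual-sect}

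In this section and the next, $X,F,G,\cM$ are as in Proposition \ref{Alg}, and we write $n$ in place of $\hat n$. We assume that
$$
n\geq2,\qquad \dim V,\ \dim V'\leq2n+2,\qquad D_F=\cM+D',\quad D'\neq0.
$$
Put $Y=F(X)$, and let $d=\deg Y$ and $\delta=\deg F$. An {\it $n$-plane} is a projective subspace of dimension $n$.

\begin{prop}\label{Scroll}
We have $\dim V=2n+2$, and $Y$ is swept out by $n$-planes.
\end{prop}

For a smooth point $y\in Y$, let $T_y\subset V$ be the affine tangent space, and put
$$
P_y=\bP(T_y^\perp),\qquad Y_y=Y\cap y^\perp.
$$
Then $\dim P_y=\dim V-n-3\leq n-1$. Identifying a point $z$ with the hyperplane $z^\perp$, the closure of $\bigcup P_y$ is the dual variety $Y^\vee$. We use three classical facts (see \cite{GH79}, \cite{Zak93}).
\begin{itemize}
\item For general $y$, we have $\dim Y^\vee=\dim P_y+k$, where $k$ is the general rank of the quadrics in the second fundamental form of $Y$ at $y$.
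\item A general fiber of the Gauss map is linear, and its tangent space is the common kernel of these quadrics.
\item Biduality: $Y^{\vee\vee}=Y$, and a general tangent hyperplane is tangent to $Y$ along the linear space of hyperplanes tangent to $Y^\vee$ at the corresponding point.
\end{itemize}

Let $\Sigma\subset X$ be the preimage of a general linear subspace of codimension $n-1$. It is a smooth connected surface, and all intersection numbers below are computed on $\Sigma$. In particular $H^2=\delta d$.

\begin{lem}\label{Split}
Let $w$ be general, $y=F(w)$, and $D_{F,w}=B_1+B_2$ with $B_1,B_2$ effective and nonzero. Then $F(B_1\cap B_2)\subset P_y$, and
\begin{equation}\label{Hodge}
B_1\cdot B_2\geq\frac{(H\cdot B_1)(H\cdot B_2)}{H^2}>0.
\end{equation}
\end{lem}

\begin{proof}
Since $w$ is general, the decomposition extends to the slices over a neighborhood of $w$. If $z\in B_1\cap B_2$, then near $(z,w)$ the section $r_F$ is a product of two functions vanishing at $(z,w)$. Hence $\partial_{\bar w}r_F(z,\bar w)=0$, which says that $F(z)\perp T_y$.

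No component of $D_{F,w}$ is contracted by $F$, so $H\cdot B_i>0$. The Hodge index theorem gives $B_1^2\leq(H\cdot B_1)^2/H^2$, and \eqref{Hodge} follows from $B_1\cdot B_2=H\cdot B_1-B_1^2$.
\end{proof}

Since $\dim P_y<n$, the lemma shows that $D_F$ is reduced. Applied to $Q_w+D'_w$, it shows that $F(Q_w\cap D'_w)$ meets a general linear space of codimension $n-1$. Therefore
\begin{equation}\label{P}
\dim V=2n+2,\qquad \dim P_y=n-1,\qquad P_y=F(Q_w\cap D_w').
\end{equation}
In particular $Y^\vee\subset Y$.

\begin{proof}[Proof of Proposition \ref{Scroll}]
We have $n-1+k=\dim Y^\vee\leq n+1$, so $k\leq2$. If $k\leq1$, the second fundamental form is spanned by a single square. The Gauss fibers are then $n$-planes, since $Y$ is not linear, and we are done.

Assume from now on that $k=2$. Then $Y^\vee=Y$. In particular $Y$ is not a cone, because the dual of a cone lies in a hyperplane. For general $y$, a general point $z\in P_y$ is a general point of $Y$, and $y\in P_z$ by biduality. The section $Y_y$ is singular along $P_y$ and has a Hessian of rank two at $z$. The surface $F(\Sigma)$ meets $P_y$ in one such point $z$. The curve $Y_y\cap F(\Sigma)$ has a node there, and $F$ is unramified over $z$. By Lemma \ref{Split}, different components of $D_{F,w}\cap\Sigma$ can meet only at the $\delta$ nodes lying over $z$.
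\smallskip

\noindent{\bf Step 1: reduction to $d\leq4$.} Suppose first that $Y_y$ is reducible, and split it into parts of degrees $d_1,d_2$. Let $B_1,B_2$ be the corresponding parts of $D_{F,w}$. Then $B_1\cdot B_2\leq\delta$ and $H\cdot B_i=\delta d_i$, so \eqref{Hodge} gives $d_1d_2\leq d_1+d_2$. If $Y_y$ has a component of degree one, this is an $n$-plane that moves with $y$, and we are done. Otherwise $d_1=d_2=2$.

Suppose next that $Y_y$ is irreducible. Let $j$ be the degree of $Q_w\to Y_y$, so that $D_w'\to Y_y$ has degree $\delta-j$. Of the $2\delta$ branches at the nodes, $2j$ belong to $Q_w$. Thus \eqref{Hodge} gives
$$
\frac{d\,j(\delta-j)}{\delta}\leq Q_w\cdot D'_w\leq2\min(j,\delta-j),
$$
and again $d\leq4$.

A general curve section of $Y$ spans a $\bP^{n+1}$. Since $d\leq4$, it is either rational, or $n=2$ and it is a smooth elliptic quartic.
\smallskip

\noindent{\bf Step 2: rational curve sections.} On a resolution of $Y$, the Kodaira--Ramanujam vanishing theorem shows that $H^1(\mathcal O)$ injects into that of a general hyperplane section, down to curves. So all these groups vanish, and the hyperplane bundle has $d+n+1$ independent sections. Hence $Y$ is a finite birational linear projection of a variety of minimal degree $d\geq3$. Such a variety is a rational normal scroll or a cone over the Veronese surface \cite{EH87}. As $Y$ is not a cone, it is swept out by $n$-planes.
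\smallskip

\noindent{\bf Step 3: elliptic curve sections.} It remains to exclude the case $n=2$, $d=4$, with smooth elliptic curve sections, assuming that $Y$ is not swept out by planes. Here $Y$ is smooth in codimension one. The curve $Y_y\cap F(\Sigma)$ lies in the smooth locus and has arithmetic genus one, so it is not a union of two conics meeting in a single node. By Step 1, $Y_y$ is irreducible.

Take $z\in Y$ general and $y,y'\in P_z$ general. Then $Z=Y\cap\bP(T_z)=Y_y\cap Y_{y'}$ is a curve, and as a cycle it has degree four. Both $Y_y$ and $Y_{y'}$ are double at $z$, so this cycle has multiplicity at least four at $z$. Equality must hold. Hence $Z$ is a union of lines through $z$, and the two tangent cones have no common component.

These tangent cones span a pencil of singular conics, namely the second fundamental form at $z$. By Bertini's theorem they have a common singular point, which is then the only base point. So the Gauss fibers are lines, and $Z$ is the Gauss fiber through $z$. This fiber is contained in the contact locus $P_y$ of $y^\perp$, so it equals $P_y$. Writing $\Lambda=P_z$, so that $\bP(T_z)=\Lambda^\perp$, we have shown for a general Gauss fiber $\Lambda$ that
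\begin{equation}\label{star}
Y\cap\Lambda^\perp=\bP(T^\perp),
\end{equation}
where $T$ is the tangent space of $Y$ along $\Lambda$.

We now use the signature. Parametrize the Gauss fibers $\Lambda_s$ by a smooth connected projective surface $S$, and let $\gamma(s)$ be the Gram determinant of a local holomorphic frame of $\Lambda_s$. Then $\gamma<0$ on the lines that meet the ball, while $\gamma>0$ on $P_y$ for $y$ in the ball. So $\gamma$ changes sign across a real hypersurface, which is Zariski dense in $S$. Choose a general point $s_0$ of this hypersurface. Then \eqref{star} holds for $\Lambda_{s_0}$, and $\gamma$ is a unit times an odd power of a local defining function.

Choose the frame $a(s),b(s)$ so that $a(s_0)$ spans the radical of $\Lambda_{s_0}$ and $b(s_0)$ is a unit vector. By \eqref{star}, $a(s_0)$ is orthogonal to $T$, which contains all first derivatives of $a$ and $b$ at $s_0$. From $\gamma=\langle a,a\rangle\langle b,b\rangle-|\langle a,b\rangle|^2$ we obtain, at $s_0$,
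$$
d\gamma=0,\qquad \partial_v\bar\partial_v\gamma=\langle\partial_va,\partial_va\rangle-|\langle\partial_va,b\rangle|^2.
$$
The odd power is therefore at least three, so the last expression vanishes. The Hermitian form is semidefinite on $a(s_0)^\perp$, with radical spanned by $a(s_0)$. Hence $\partial_va\in\Lambda_{s_0}$ for all $v$.

By Zariski density, a general $\Lambda_s$ contains a point $a(s)$ with $da\in\Lambda_s$. This point is unique, since $\Lambda_s$ is not constant. If it moved, it would trace a curve whose tangent lines are the $\Lambda_s$, and these would depend on only one parameter. So it is fixed and $Y$ is a cone, a contradiction.
\end{proof}

\section{The Base Curve}\label{Base-sect}

\begin{prop}\label{Ruling}
There are a smooth projective curve $C$, a subbundle $\cE\subset V\otimes\mathcal O_C$ of rank $n+1$, and an antiholomorphic involution $\iota$ of $C$ without fixed points, such that the following hold.
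\medskip

\noindent{\rm{\bf (i)}} $Y=\bigcup_x\bP(\cE_x)$, and $\cE_{\iota x}=\cE_x^\perp$ for all $x\in C$.
\smallskip

\noindent{\rm{\bf (ii)}} A general point of $Y$ lies on exactly one $n$-plane in $Y$. This defines a rational map $\pi\colon X\dashrightarrow C$, and $D'_w$ is the fiber of $\pi$ over $\iota\pi(w)$.
\smallskip

\noindent{\rm{\bf (iii)}} $F$ and $G$ are birational onto their images, and a general $w$ is determined by $Q_w$.
\end{prop}

\begin{proof}
Let $\Lambda$ be a general member of any irreducible family of $n$-planes covering $Y$. Let $w$ vary in a component of $F^{-1}(\Lambda)$ that dominates $\Lambda$. The divisors $D_{F,w}=Q_w+D'_w$ then form a linear system. By (S1), each component of $Q_w$ moves in it with $n\geq2$ parameters, so the system is not composed with a pencil. By Bertini's theorem its general moving part is irreducible. Thus $Q_w$ is the moving part and $D'_w$ is the fixed part.

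It follows that $F(D'_w)\subset\Lambda^\perp$, and equality holds since both have dimension $n$. So $\Lambda=F(D'_w)^\perp$ is the only $n$-plane through $F(w)$. The planes $\Lambda^\perp$ also cover $Y$, so they belong to the same family. This proves (i) and (ii), with $C$ the normalization of the family. At a fixed point of $\iota$ the space $\cE_x$ would be isotropic, which is impossible.

The description of $Q_w$ as the moving part shows that it depends only on $F(w)$. Conversely, $F(Q_w)$ spans the hyperplane $F(w)^\perp$. Indeed, it contains $P_y$ by \eqref{P}, and the projection from $P_y$ sends $F(z)$ to $\partial_{\bar w}r_F(z,\bar w)$, which fills an open set by (S2). So $F(w)$ and $Q_w$ determine each other.

The same is true of $G(w)$ and $Q_w$. If $D_G\neq\cM$, this follows by symmetry. If $D_G=\cM$, it holds because $Q_w$ is then the divisor of $r_G(\cdot,\bar w)$. Since $(F,G)$ is birational, (iii) follows.
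\end{proof}

For the rest of this section we write $D_G=\cM+D''$ and assume that $D''\neq D'$. If $D''\neq0$, then Proposition \ref{Ruling} applies to $G$ and gives $C',\cE',\iota',\pi'$. After blowing up, $\pi$ and $\pi'$ are morphisms; we write $X_p$ for the fiber of $\pi$ over $p$. Since $D'-D''=D_F-D_G$,
\begin{equation}\label{class}
\text{the linear equivalence class of $D'_w-D''_w$ is independent of $w$.}
\end{equation}

\begin{lem}\label{Rat}
If $C$ is rational, there are birational coordinates $(x,z)$ on $X$ in which $\cM$ is the complexified unit sphere, $F\sim\cW$, and either $G\sim L$ or $G\sim\cW\circ R$ for an automorphism $R$ of $\bS^{2n+1}$.
\end{lem}

\begin{proof}
Choose a coordinate $x$ on $C$ with $\iota x=-1/\bar x$. Then $r_F=(1+|x|^2)\,r$, where $r$ is a Hermitian section of an external product of line bundles, with divisor $\cM$. Write $r=\sum\pm|s_i|^2$ with the $s_i$ linearly independent, and let $\nu$ be the number of minus signs. Let $W$ be the span of the $s_i$, with the Hermitian form $[\cdot,\cdot]$ in which they are orthonormal with these signs.

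By Proposition \ref{Ruling}(iii), $W$ defines a birational map of $X$ onto its image in $\bP(W^*)$. So $\dim W=n+1+m$ with $m\geq1$. On a general fiber of $\pi$, the elements of $W$ restrict to the space of all linear forms. Put
$$
W_0=\{s\in W: xs\in W\}.
$$
For general $x_0$, the space $(x-x_0)W_0$ lies in the kernel of restriction to the fiber over $x_0$. Hence $\dim W_0\leq m$.

The kernel of the map $(s,s')\mapsto s+xs'$ on $W\oplus W$ is $Z=\{(xs,-s):s\in W_0\}$. The numbers of positive and negative squares of $r_F=\sum\pm(|s_i|^2+|xs_i|^2)$ are those of the Hermitian form on $Z^\perp\subset W\oplus W$. Comparing ranks gives
$$
2n+2=2(n+1+m)-\dim Z-\dim(Z\cap Z^\perp).
$$
Therefore $Z$ is isotropic of dimension $m$. Counting negative squares now gives $2\nu-m=1$. In summary,
\begin{equation}\label{iso}
\dim W_0=m=2\nu-1,\qquad [s,s']+[xs,xs']=0\quad(s,s'\in W_0).
\end{equation}

We claim that $m=1$. If $D''=0$, then $r$ and $r_G$ have the same divisor and the same sign near $\hat M$, so $\nu=1$ and $m=1$. If $D''\neq0$, then $C'$ is rational by \eqref{class}, and there are two cases.

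Suppose that the two rulings coincide. After a unitary fractional linear change of $x$, we have $r_G=(1+c|x|^2)\,r$ with $c>0$, $c\neq1$. Applying \eqref{iso} to $G$ gives $[s,s']+c[xs,xs']=0$ on $W_0$. So $W_0$ is isotropic. Then $\nu\geq m$, which forces $m=1$.

Suppose that the two rulings differ. In $\bP(W^*)$ both consist of $n$-planes. Fix general planes $\Lambda_1,\Lambda_2$ of the first. A general plane of the second meets them in two distinct hyperplanes. It therefore lies in the span of $\Lambda_1$ and $\Lambda_2$, and $\dim(\Lambda_1\cap\Lambda_2)\geq n-2$. Hence $\dim\bP(W^*)\leq n+2$, i.e.\ $m\leq2$. As $m$ is odd, $m=1$.

Thus $W$ is Lorentzian of dimension $n+2$, and $W_0=\bC s$. The Gram matrix of $s,xs$ is nonzero and has trace zero. After a unitary fractional linear change of $x$ and a rescaling of $s$, it is $\operatorname{diag}(-1,1)$. Completing $s,xs$ to an orthonormal basis and dividing by $s$, we obtain coordinates in which
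$$
r=|x|^2+\|z\|^2-1,\qquad r_F=(1+|x|^2)\,r=\|\cW(x,z)\|^2-1.
$$
If $D''=0$, then $G\sim L$. Otherwise the same argument applies to $G$, with another orthonormal basis of $W$.
\end{proof}

\begin{lem}\label{Gen1}
If $C$ is not rational, then it has genus one, $C'=C$, and $\iota'\iota$ is a nonzero translation. Moreover, there is an orthogonal decomposition $V=\Pi_0\oplus\dots\oplus\Pi_n$ into two-dimensional spaces, and there are maps $\xi_j\colon C\to\bP(\Pi_j)$ of degree two, such that
$$
\cE_x=\xi_0(x)\oplus\dots\oplus\xi_n(x),\qquad x\in C.
$$
\end{lem}

\begin{proof}
The divisors $D'_w$ are not linearly equivalent to one another, so $D''\neq0$ by \eqref{class}. The general fibers of $\pi'$ are rational and hence are contracted by $\pi$. So the two rulings coincide. By \eqref{class}, the nontrivial automorphism $\iota'\iota$ acts trivially on the Jacobian of $C$. Thus $C$ has genus one and $\iota'\iota(p)=p+c$ with $c\neq0$.

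For $\xi\in V$, put $s_\xi=\langle F(\cdot),\xi\rangle$, and let $|V|$ be the linear system of these sections. Define $|V'|$ likewise. The section $s_\xi$ vanishes on $X_p$ exactly when $\xi\in\cE_{\iota p}$. For general $p$, the general members of $|V|-X_p$ are the divisors $Q_w$ with $w\in X_{\iota p}$. The same is true of $|V'|-X_{p+c}$. So, for $p$ outside a finite set and every effective divisor $B$,
\begin{equation}\label{transfer}
B+X_p\in|V|\iff B+X_{p+c}\in|V'|.
\end{equation}

We claim that, for $p$ and $q$ outside a finite set,
\begin{equation}\label{pencil}
B+X_p+X_q\in|V|\ \Longrightarrow\ B+\pi^*|p+q|\subset|V|.
\end{equation}
Here $|p+q|$ is the pencil of degree two on $C$ containing the divisor $p+q$. If $p=q$, two applications of \eqref{transfer} give $B+X_{p+c}+X_{p-c}\in|V|$. This is a second member of the pencil, so the claim holds. If $p\neq q$, then $B+X_{p+c}+X_q$ and $B+X_p+X_{q+c}$ are distinct members of $|V'|$. So $|V'|$ contains the pencil they span. Applying \eqref{transfer} to its general member proves the claim.

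Suppose now that we have split off some of the $\Pi_j$, so that $V=\bigoplus\Pi_j\oplus V^\circ$ orthogonally and $\cE=\bigoplus\xi_j\oplus\cE^\circ$ with $\cE^\circ\subset V^\circ$. Assume that $\cE^\circ$ has rank $k\geq1$. The pairing $\cE^\circ_x\times\cE^\circ_y\to\bC$ vanishes on the graph $x=\iota y$. Dividing by the equation of the graph, we obtain a $k\times k$ matrix of sections $K(x,\bar y)$.

The determinant of the original pairing is a section of an external product of line bundles. If $\det K$ vanished only along fibers of the two projections, the class of the divisor $k\cdot\iota y$ would be independent of $y$, which is false. Hence $\det K(p,\bar y)=0$ on a curve along which both $p$ and $y$ vary. At a general point of this curve, choose $0\neq\xi\in\cE^\circ_y$ in the kernel of $K(p,\bar y)$. Then $s_\xi$ vanishes on the divisor $X_p+X_q$, where $q=\iota y$.

By \eqref{pencil}, the sections $h\,s_\xi$, with $h\in H^0(C,\mathcal O(p+q))$, correspond to a two-dimensional subspace $\Pi\subset V$. Like $s_\xi$, they vanish on the summands $\xi_j$, so $\Pi\subset V^\circ$. For each $x\in C$, the member of $|p+q|$ through $\iota x$ gives a line $\xi(x)\subset\Pi\cap\cE_x$. The resulting map $C\to\bP(\Pi)$ is holomorphic of degree two, and $\xi(x)\perp\xi(\iota x)$.

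The Hermitian form on $\Pi$ is nonzero, since $V$ is Lorentzian. It cannot have rank one, since $\xi(x)$ and $\xi(\iota x)$ both move. So it is nondegenerate. As $\cE_x\perp\xi(\iota x)$, the orthogonal projection of $\cE_x$ to $\Pi$ lies in $\xi(x)$. Thus $\Pi$ splits off, and the lemma follows by induction.
\end{proof}

\section{Proofs of Theorems \ref{Main} and \ref{Ell}}

Put $\Gamma=\bZ+i\tau\bZ$. Modulo $\Gamma$, the functions $\vartheta_2$ and $\vartheta_3$ have single simple zeros, at $1/2$ and $(1+i\tau)/2$ respectively. The function $\vartheta_3$ is positive on $\bR$ and on $i\bR$, and $\vartheta_2$ is positive on $(-1/2,1/2)$. The defining series give $\overline{\alpha_\nu(y)}=\alpha_{-\nu}(\bar y)$ and
\begin{equation}\label{per}
\alpha_\nu(x+1)=e^{2\pi i\nu}\alpha_\nu(x),\qquad \alpha_\nu(x+i\tau)=e^{2\pi\tau-4\pi ix}\alpha_\nu(x).
\end{equation}
Multiplying two theta series, and summing over the sum and the difference of the indices, gives the classical addition formulas
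\begin{equation}\label{add}
\begin{aligned}
\vartheta_3(x+\bar y)\,\vartheta_3(x-\bar y)&=\alpha_0(x)\overline{\alpha_0(y)}+\alpha_1(x)\overline{\alpha_1(y)},\\
\vartheta_2(x+\bar y)\,\vartheta_3(x-\bar y)&=\beta_+(x)\overline{\beta_+(y)}-\beta_-(x)\overline{\beta_-(y)}.
\end{aligned}
\end{equation}
In particular, $\alpha_0,\alpha_1$ have no common zero, and neither do $\beta_+,\beta_-$. Hence $\beta_+\neq0$ for $|\re x|\leq1/4$. If $\varrho$ denotes the left side of \eqref{E} minus the right side, then
\begin{equation}\label{quot}
\|\Psi_t\|^2-1=\frac{\vartheta_3(x-\bar x+2it)}{|\beta_+(x+it)|^2}\,\varrho.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Ell}{\rm(i)}]
Clearly $d\varrho\neq0$ on $E$, and $\Psi_t(E)\subset\bS^{4n+1}$ by \eqref{quot}. The map $\Psi_t$ is an immersion wherever $(\beta_-/\beta_+)'(x+it)\neq0$. At each point of $E$ this holds for some $t$, so $E$ is strictly pseudoconvex.

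By \eqref{quot}, $\Psi_t\sim\Psi_{t'}$ exactly when the quotient of $\vartheta_3(x-\bar y+2it)$ by $\vartheta_3(x-\bar y+2it')$ has the form $h(x)\overline{h(y)}$. This requires the zeros to cancel, i.e.\ $2(t-t')\in\tau\bZ$. Conversely, this condition suffices, by the quasi-periodicity of $\vartheta_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Apply Proposition \ref{Alg}. If $D_F=D_G$, then $f\sim g$ on an open set by Lemma \ref{Unique}, and hence on $M$. So $D_F\neq D_G$, and we may assume that $D_F\neq\cM$. Since $\dim V,\dim V'\leq N+2\leq2\hat n+2$, Sections \ref{Dual-sect} and \ref{Base-sect} apply. Proposition \ref{Scroll} gives $2\hat n+2=\dim V\leq N+2\leq2n+2$. Thus $\hat n=n$, $N=2n$, and $\Phi$ is a local CR diffeomorphism onto $\hat M$.

If $C$ is rational, Lemma \ref{Rat} gives (i) on an open subset of $M$. Otherwise Lemma \ref{Gen1} applies, and we may assume that $\Pi_0$ is indefinite and the other $\Pi_j$ are positive definite. The quotient $C/\iota$ is a flat Klein bottle. So for some $\tau>0$ we may take
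$$
C=\bC/\Gamma,\qquad \iota x=\bar x+(1+i\tau)/2.
$$

We have $\xi_j(x)\perp\xi_j(y)$ exactly when $\xi_j(x)=\xi_j(\iota y)$. Since $\xi_j$ has degree two, the divisor $D_{\xi_j}$ is the sum of the graph $x=\iota y$ and a curve $x+\bar y=\epsilon_j$. Hermitian symmetry gives $\bar\epsilon_j\equiv\epsilon_j$ modulo $\Gamma$, so $\im\epsilon_j$ is $0$ or $\tau/2$ modulo $\tau$. The curve meets the diagonal $x=y$ exactly when $\Pi_j$ contains null vectors, and also exactly when $\im\epsilon_j\equiv0$. After a real translation of $x$ we therefore have
$$
\epsilon_0=1/2,\qquad \epsilon_j=(1+i\tau)/2-2\lambda_j\quad(j\geq1),\qquad\lambda_j\in\bR.
$$
By \eqref{add} and Lemma \ref{Unique}, in suitable orthonormal bases,
$$
\xi_0=[\beta_+(x):\beta_-(x)],\qquad \xi_j=[\alpha_0(x+\lambda_j):\alpha_1(x+\lambda_j)].
$$
Replacing $x$ by $x+1/2$ if necessary, which changes the sign of $\vartheta_2(x+\bar y)$, we may assume that the first basis vector of $\Pi_0$ is the negative one. Using these representatives and writing points of $\bP(\cE)$ as $[\xi_0(x)+\sum z_j\xi_j(x)]$, we obtain $F\sim\Psi_0$. Moreover, $\cM$ is the complexification of $\varrho=0$.

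It remains to identify $G$. We have $\iota'x=\iota x+c$. As $\iota'$ is an involution, $2\re c\in\bZ$. As it has no fixed points, $\re c\in\bZ$. So we may take $c=-2it$ with $t$ real. By \eqref{per}, $\Psi_t$ is a rational map on $X$. By \eqref{quot}, its divisor is $\cM$ plus the pullback of the graph of $\iota'$, which is $D_G$. Lemma \ref{Unique} gives $G\sim\Psi_t$. This proves (ii) on an open subset of $M$.

Finally we pass to an arbitrary point $p\in M$. In both cases, the preimage of the target sphere under the birational morphism $\bP(\cE)\to Y$ is the model hypersurface, namely $\bS^{2n+1}$ or a quotient of $E$ by translations. The morphism is an immersion along it. Hence the germ of $Y$ at a point of the sphere is a finite union of smooth branches. By unique continuation, the holomorphic extension of $f$ maps a connected one-sided neighborhood of $p$ into $Y$, and so into one branch. This gives a smooth CR map $\phi$ into the model with $f=F\circ\phi$ near $p$. It is a local diffeomorphism because $f$ is an immersion. The rational identity $g=(G\circ F^{-1})\circ f$ holds on a dense open subset of $M$, again by unique continuation. So $g=G\circ\phi$ near $p$ by continuity.
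\end{proof}

\begin{proof}[Proof of Theorem \ref{Ell}{\rm(ii)}]
Let $g$ be an embedding of $U$ that is not congruent to $f=\Psi_0$. As in the preceding proof, $\hat n=n$. The closure $Y$ of the image of $\Psi_0$ is swept out by the $n$-planes $x=\text{const}$. By \eqref{add}, the planes over $x$ and $\iota x$ are orthogonal, where $\iota x=\bar x+(1+i\tau)/2$. Thus $D_F\neq\cM$.

The elliptic functions $(\beta_-/\beta_+)(x)$ and $(\alpha_1/\alpha_0)(x+\lambda_1)$ have degree two. By \eqref{add}, they are invariant under the distinct involutions $x\mapsto i\tau/2-x$ and $x\mapsto-2\lambda_1-x$. So they generate the function field of $\bC/\Gamma$, and the base curve of Proposition \ref{Ruling} is $\bC/\Gamma$. Lemma \ref{Gen1} and the identification of $G$ above now give $g\sim\Psi_t$.

Each $\Psi_t$ is full, so $U$ has no embedding of codimension less than $n$.
\end{proof}

\section{Examples and Concluding Remarks}\label{Examples}

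The first example shows that the second statement of Corollary \ref{Cor} fails for $N=2n+1$.

\begin{ex}{\rm
Let $M=\{\|z\|^2+|x|^2+|x|^4=1\}\subset\bC\times\bC^n$, $n\geq2$. The map $(x,x^2,z)$ is a full embedding into $\bS^{2n+3}$. By the first statement of Corollary \ref{Cor}, $M$ is not spherical, so $\mu(M)=1$. Multiplying the defining function by $1+|x|^2$ shows that $(\sqrt2\,x^2,x^3,z,xz)$ is a second full embedding, with $N=2n+1$.}
\end{ex}

For $n=1$, Faran \cite{Fa82} found two maps $\bS^3\to\bS^5$ besides the linear and Whitney maps. There are also further non-spherical exceptions, coming from curves of genus two.

\begin{ex}{\rm
Let $B$ be a positive definite real $2\times2$ matrix, and put
$$
\theta(x)=\sum_{m\in\bZ^2}(-1)^{m_1m_2}e^{-\pi m\cdot Bm+2\pi im\cdot x},\qquad x\in\bC^2.
$$
For $\sigma\in\{0,1\}^2$, put
$$
\theta_\sigma(x)=\sum_{k\in\sigma+2\bZ^2}i^{k_1k_2}e^{-\pi k\cdot Bk/2+2\pi ik\cdot x}.
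$$
The computation leading to \eqref{add} now gives
$$
\theta(x+\bar x)\,\theta(x-\bar x)=|\theta_{00}|^2+|\theta_{01}|^2+|\theta_{10}|^2-|\theta_{11}|^2.
$$
When $B$ is close to a small multiple of the identity, $\theta$ is positive at $0$ and negative at $(1/2,1/2)$. Take such a $B$, chosen generically. Then the tube $\theta(2\re x)=0$ is mapped into $\bS^5$ by
$$
x\mapsto\big(\theta_{00},\theta_{01},\theta_{10}\big)(x+it)\big/\theta_{11}(x+it),\qquad t\in\bR^2.
$$
These maps are generically immersive, so the tube is strictly pseudoconvex at its general point. They are pairwise non-congruent for small $t$, because the divisors $\theta(x-\bar y+2it)=0$ are distinct. Their images lie in a Kummer surface, which is not unirational. Since local maps between spheres are rational \cite{Fo89}, the tube is not spherical.}
\end{ex}

Thus a non-spherical hypersurface in $\bC^2$ can have a two-parameter family of inequivalent embeddings in codimension one. We leave the complete classification for $n=1$ open.

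\end{document}
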